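# Sharp moments of word maps on unitary groups, via a Frobenius-type inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $w\neq1$ be a word evaluated at independent Haar unitaries of size $d$, and let $c_m$ be the $m$-th coefficient of the characteristic polynomial. Avni and Glazer proved that $\mathbb E|c_m(w)|^2\le\binom dm^{2(1-\epsilon(w))}$. We determine every even moment of $c_m(w)$ up to a factor $1+O(d^{-2})$, uniformly in $m$. In particular, $\mathbb E|c_m(w)|^2=1+O(d^{-2})$ unless $w$ is a proper power. The main tool is an inequality, valid in every compact group, that extends Frobenius' commutator formula to all non-power words. It also gives nearly optimal Fourier decay up to degree $\exp(\eta d^2)$, and sine-process universality for the eigenvalues of non-power words.

## 1. Introduction

For a compact group $G$, a word $w\in F_r$ and a class function $\phi$, put
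$$\mathbb E_w\phi=\int_{G^r}\phi(w(g_1,\dots,g_r))\,dg_1\cdots dg_r .$$
Haar measures are probability measures. Conjugating $w$ does not change $\mathbb E_w$. We therefore assume throughout that $w$ is nontrivial and cyclically reduced, and write $\ell$ for its length. A *non-power* is a nontrivial word that is not a proper power.

For $g\in U(d)$, let $c_m(g)$ be the coefficient of $t^{d-m}$ in $\det(t-g)$. Put $m_*=\min(m,d-m)$.

### Previous results

Avni and Glazer [AG, Theorem 1.1] proved that
$$\mathbb E_w|c_m|^2\le\binom dm^{2(1-\epsilon(w))},\tag{1}$$
where one may take $\epsilon(w)=\frac1{72}(25\ell)^{-2\ell}$ for large $d$. They also proved the bound $(22\ell)^{m\ell}$ for $d\ge m\ell$. They expected that $1/\epsilon(w)$ could be made polynomial in $\ell$ for large $d$, and conjectured a power saving $|\mathbb E_w\chi|\le\chi(1)^{1-\epsilon(w)}$ for all irreducible characters $\chi$.

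Avni, Glazer and Larsen [AGL] proved this power saving for $\chi(1)\le2^{Cd^\alpha}$, for $\chi(1)\ge2^{Cd^2\log d}$, for symmetric powers, and for the words $x^\ell$. Here $C,\alpha>0$ depend on $w$.

The very recent preprint [P1] concerns character estimates and mixing of word measures on compact Lie groups. I did not have access to its full text, and I claim no priority for power savings as such. A saving with $\epsilon\le1$ gives neither the asymptotic formula nor the negative exponents proved below.

Decay of $\mathbb E_w\chi$ was known for *stable* characters, whose defining partitions stay fixed as $d\to\infty$. For non-power $w$:

- The bound $O(1/\chi(1))$ for polynomial stable characters of $U(d)$ follows from work of Magee–Puder [MP] and Duncan–Howie; see [MS, Theorem 3.1].
- Magee and de la Salle [MS] obtained $O(\chi(1)^{-1/6})$ for all stable characters of $U(d)$.
- Cassidy [C] obtained $O(1/\chi(1))$ for stable characters of $S_d$.
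- Ta Shma [T] obtained $O(1/\chi(1))$ for all stable characters of $U(d)$. He also obtained $O(\chi(1)^{-\kappa})$, in both families, for words with a $\kappa$-alternating partial stacking.

The implied constants in these results depend on the partitions, so they describe $c_m$ only for fixed $m$.

### New results

**Theorem 1.** Let $G=U(d)$, and write $w=u^p$ with $u$ a non-power and $p\ge1$.

(a) For all $d$ and all $0\le m\le d$,
$$\mathbb E_w|c_m|^2\le(m_*+1)^{(\ell-1)^2}.$$

(b) For each integer $k\ge1$, uniformly in $0\le m\le d$,
$$\mathbb E_w|c_m|^{2k}=\bigl(1+O_{\ell,k}(d^{-2})\bigr)\int_{U(d)}|c_m(g^p)|^{2k}\,dg .$$
In particular, $\mathbb E_w|c_m|^2\asymp_\ell(m_*+1)^{p-1}$. If $w$ is a non-power, then
$$\mathbb E_w|c_m|^2=1+O_\ell(d^{-2}).$$

At $m=\lfloor d/2\rfloor$ the bound (1) is exponential in $d$, while the true order is $d^{p-1}$. The error $d^{-2}$ is attained by the commutator.

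The main tool is the following inequality. Let $\ell_i^{\pm}$ be the number of occurrences of $x_i^{\pm1}$ in $w$, put $\ell_i=\ell_i^++\ell_i^-$, and define
$$M_w(\chi)=\prod_{i=1}^r\int_G\chi^{\ell_i^+}\,\overline\chi^{\,\ell_i^-}.$$

**Theorem 2.** Let $G$ be any compact group and $\chi$ an irreducible character.

(a) $\mathbb E_w|\chi|^2\le\prod_i\int_G|\chi|^{2\ell_i}$.

(b) If $w$ is a non-power, then
$$|\mathbb E_w\chi|\le\frac{M_w(\chi)}{\chi(1)}.$$
If $w$ has a $\kappa$-alternating stacking (see §2.2), the denominator can be replaced by $\chi(1)^\kappa$.

Frobenius' formula $\mathbb E_{[x,y]}\chi=1/\chi(1)$ is a case of equality.

For stable characters, $M_w(\chi)$ is bounded. Thus (b) contains the $O(1/\chi(1))$ results listed above. It gives the same bound for irreducible constituents of a fixed tensor power of the defining representation of $O(d)$ or $Sp(d)$, or of the permutation representation of $GL_d(\mathbb F_q)$ on $\mathbb F_q^d$ with $q$ fixed. Our stackings are total orders, so we do not recover Ta Shma's refinement for partial stackings.

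**Theorem 3.** Let $G=U(d)$ or $SU(d)$, and let $0<\delta<1$.

(a) Put $\eta=\frac1{48}\exp(-48\ell^2/\delta)$. Every irreducible $\chi$ with $\chi(1)\le\exp(\eta d^2)$ satisfies $\mathbb E_w|\chi|^2\le\chi(1)^{2\delta}$. If $w$ is a non-power, it also satisfies
$$|\mathbb E_w\chi|\le\chi(1)^{-1+\delta}.$$

(b) There are a non-power word $v$ and a constant $C$, depending only on $\delta$, such that for all large $d$ some irreducible $\chi$ with $\chi(1)\le\exp(Cd^2)$ has $|\mathbb E_v\chi|>\chi(1)^{1-\delta}$.

So, for general non-power words, neither the exponent $-1$ nor the scale $d^2$ in (a) can be improved. Part (a) also gives (1) with $\epsilon=1-48\ell^2/\log(d/48)$ for large $d$. We do not treat the conjecture of [AG] above degree $\exp(\eta d^2)$.

Finally, fix $\theta\in\mathbb R$. For $g\in U(d)$, let $\Xi(g)$ be the counting measure, with multiplicity, of those $x\in\mathbb R$ for which $\exp(i\theta+2\pi ix/d)$ is an eigenvalue of $g$.

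**Theorem 4.** Let $w=u^p$ with $u$ a non-power, and let $X_1,\dots,X_r$ be independent Haar elements of $U(d)$, or of $SU(d)$. As $d\to\infty$, the point process $\Xi(w(X_1,\dots,X_r))$ converges in law to the superposition of $p$ independent sine processes, each of intensity $1/p$.

For bulk universality in the different setting of polynomials in Wigner matrices, see [P2].

### Borrowed ideas

Stackings are due to Louder and Wilton [LW], and alternation is due to Ta Shma [T]. Cycle-counting theorems of the kind proved in [LW] were applied to word measures in [HP, MS, C, T]. Here a stacking is used differently: it specifies the order in which to decompose tensor products and contract the resulting tensors. The bases we use are the standard sequential-coupling, or matrix-product, bases. For standard facts about symmetric functions, see [M, Chapter I].

## 2. Proof of Theorem 2

Write $w=x_{i_1}^{\varepsilon_1}\cdots x_{i_\ell}^{\varepsilon_\ell}$ with $\varepsilon_j=\pm1$. We may assume that every generator occurs.

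Let $C_w$ be the cycle with vertices and edges indexed by $\mathbb Z/\ell$, in which edge $j$ has label $i_j$. Its source and target are
$$(\iota(j),\tau(j))=\begin{cases}(j-1,j)&\text{if }\varepsilon_j=1,\\(j,j-1)&\text{if }\varepsilon_j=-1.\end{cases}$$
Let $E_i$ be the set of edges labelled $i$. Since $w$ is cyclically reduced,
$$\iota\text{ and }\tau\text{ are injective on each }E_i.\tag{2}$$

### 2.1 Expansion in invariant tensors

Let $\rho:G\to U(D)$ have character $\chi$. Put $\rho_j=\rho$ if $\varepsilon_j=1$, and $\rho_j=\overline\rho$ otherwise. Since $\rho(g^{-1})_{ab}=\overline{\rho(g)_{ba}}$,
$$\chi(w(g_1,\dots,g_r))=\sum_{\mathbf a:\mathbb Z/\ell\to[D]}\ \prod_j\rho_j(g_{i_j})_{\mathbf a(\iota(j)),\,\mathbf a(\tau(j))}.$$

The operator $\int_G\bigotimes_{j\in E_i}\rho_j(g)\,dg$ is the orthogonal projection onto the invariant tensors. It equals $\sum_{v\in\mathcal B_i}vv^*$ for any orthonormal basis $\mathcal B_i$ of that space. Hence
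$$\mathbb E_w\chi=\sum_{\mathbf v\in\mathcal B_1\times\dots\times\mathcal B_r}Z(\mathbf v),\qquad
Z(\mathbf v)=\sum_{\mathbf a}\prod_{i=1}^rv_i(\mathbf a\circ\iota|_{E_i})\,\overline{v_i(\mathbf a\circ\tau|_{E_i})}.\tag{3}$$
There are exactly $M_w(\chi)$ choices of $\mathbf v$.

By (2), each variable $\mathbf a(z)$ occurs in exactly two of the $2r$ factors of $Z(\mathbf v)$, once in each. Take absolute values and sum over one variable at a time. At each step, Cauchy–Schwarz replaces the two factors containing that variable by their $\ell^2$ norms in that variable. The result is
$$|Z(\mathbf v)|\le\prod_i\|v_i\|^2=1.$$
This is a case of Finner's inequality [F].

The same argument applies to the disjoint union of $C_w$ and $C_{w^{-1}}$. It expresses $\mathbb E_w|\chi|^2$ as a sum of $\prod_i\int|\chi|^{2\ell_i}$ terms of modulus at most one. This proves (a).

For (b), we choose the bases so that $|Z(\mathbf v)|\le1/D$.

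### 2.2 Stackings

A *stacking* is a total order on the vertices of $C_w$ such that, for any two edges $j,j'$ with the same label,
$$\iota(j)\preceq\iota(j')\iff\tau(j)\preceq\tau(j').\tag{4}$$
It induces a total order on each $E_i$. The least edge of $E_i$ is called *low* and the greatest is called *high*. The stacking is *$\kappa$-alternating* if there are $2\kappa$ distinct edges that are alternately low and high in their cyclic order around $C_w$.

**Lemma 5** (Louder–Wilton). Every non-power word has a stacking.

*Proof.* We include a version of their argument. Among total preorders satisfying (4), choose one with the most equivalence classes. Such preorders exist, since the preorder with one class satisfies (4).

Identify equivalent vertices. Also identify equally labelled edges whose sources, and hence targets, are equivalent. This gives a connected labelled graph $\Gamma$, onto which $C_w$ maps as a closed path without backtracking. In particular, $\Gamma$ has no leaves.

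Suppose that $\dim H^1(\Gamma,\mathbb R)\ge2$. Then there is a real function $\omega$ on the edges of $\Gamma$ that is not a coboundary and has signed sum zero along this path. Its pullback to $C_w$ has the form $\omega(j)=f(\tau(j))-f(\iota(j))$. Since $\omega$ is not a coboundary on $\Gamma$, the function $f$ is nonconstant on some class.

Refine the preorder by breaking ties according to $f$. If equally labelled edges $j,j'$ have equivalent sources, then $\omega(j)=\omega(j')$, so
$$f(\tau(j))-f(\tau(j'))=f(\iota(j))-f(\iota(j')).$$
The refinement therefore satisfies (4), contradicting maximality.

Hence $\Gamma$ is a cycle. Since $w$ is a non-power, the path goes around it exactly once. Thus every class is a single vertex. ∎

### 2.3 Bases adapted to a stacking

Fix a stacking, and list $E_i$ in increasing order as $j_1,\dots,j_n$. Put $W_0=\mathbb C$. Given $W_{t-1}$, fix an orthogonal decomposition of $W_{t-1}\otimes\rho_{j_t}$ into irreducible subspaces, and let $W_t$ be any one of them.

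As the choices vary, the spaces $W_n$ form an orthogonal decomposition of $\rho_{j_1}\otimes\dots\otimes\rho_{j_n}$. Taking one unit vector from each trivial $W_n$ gives our basis $\mathcal B_i$.

Fix $v_i\in\mathcal B_i$ and its chain $W_0,\dots,W_n$. Choose orthonormal bases of these spaces, using $1$ for $W_0$ and $v_i$ for $W_n$. Write the inclusion $W_t\subset W_{t-1}\otimes\mathbb C^D$ as
$$\xi\longmapsto\sum_{a=1}^DA_{j_t}(a)\xi\otimes\delta_a ,$$
where $(\delta_a)$ is the standard basis. Then
$$v_i(a_1,\dots,a_n)=A_{j_1}(a_1)A_{j_2}(a_2)\cdots A_{j_n}(a_n).\tag{5}$$

Put $q_{j_t}=\dim W_t/\dim W_{t-1}$. We have
$$\sum_aA_j(a)^*A_j(a)=I,\qquad\sum_aA_j(a)A_j(a)^*=q_jI.\tag{6}$$
The first identity says that the inclusion is isometric. For $j=j_t$, the second sum is the partial trace over $\mathbb C^D$ of the projection onto $W_t$. It commutes with $G$ on $W_{t-1}$ and has trace $\dim W_t$, so Schur's lemma gives the identity.

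Moreover,
$$\prod_{j\in E_i}q_j=1,\qquad q_{j_1}=D,\qquad q_{j_n}=D^{-1}.\tag{7}$$
The first product telescopes. The second identity holds because $\rho_{j_1}$ is irreducible. The third holds because $W_{n-1}\otimes\rho_{j_n}$ has an invariant vector, which forces $W_{n-1}\cong\rho_{j_n}^*$.

### 2.4 Contracting from bottom to top

Fix $\mathbf v$ and substitute (5) into (3). Each of the $2r$ factors becomes a product of matrices. Call these products *tracks*, and index them by $(i,\iota)$ and $(i,\tau)$.

For a vertex $z$ and $a\in[D]$, let $T_z(a)$ be the tensor product, over all tracks, of the following matrices:

- $A_j(a)$ on track $(i_j,\iota)$, if $z=\iota(j)$;
- $\overline{A_j(a)}$ on track $(i_j,\tau)$, if $z=\tau(j)$;
- the identity matrix of the appropriate size on every other track.

By (2), the two edge-ends at $z$ lie on different tracks.

List the vertices as $z_1\prec\dots\prec z_\ell$. By (4), this list meets the matrices of every track in the order in which they appear in (5). The summand of $Z(\mathbf v)$ indexed by $\mathbf a$ is therefore the $1\times1$ matrix
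$$T_{z_1}(\mathbf a(z_1))\cdots T_{z_\ell}(\mathbf a(z_\ell)).$$
Summing over $\mathbf a$ gives
$$Z(\mathbf v)=T_{z_1}\cdots T_{z_\ell},\qquad T_z=\sum_aT_z(a).$$

For rectangular matrices $A(a)$ and $B(a)$, the sum $\sum_aA(a)\otimes B(a)$ is the block row $(A(a)\otimes I)_a$ times the block column $(I\otimes B(a))_a$. Thus, in operator norm,
$$\Bigl\|\sum_aA(a)\otimes B(a)\Bigr\|^2\le\Bigl\|\sum_aA(a)A(a)^*\Bigr\|\,\Bigl\|\sum_aB(a)^*B(a)\Bigr\|.$$
The same inequality holds with $A$ and $B$ interchanged.

The edges at vertex $z$ are $z$ and $z+1$, and (6) is preserved by complex conjugation. Hence $\|T_z\|^2\le\min(q_z,q_{z+1})$. Since $\prod_zq_z=1$,
$$|Z(\mathbf v)|^2\le\prod_{z\in\mathbb Z/\ell}\min(q_z,q_{z+1})=\prod_{z\in\mathbb Z/\ell}\min\Bigl(1,\frac{q_{z+1}}{q_z}\Bigr).\tag{8}$$

Consider the arc running forward from a low edge $j$ to a high edge $j'$. By (7), the factors with $z=j,\dots,j'-1$ have product at most $q_{j'}/q_j=D^{-2}$. (If $j=j'$, then (7) forces $D=1$.) All other factors are at most one. Hence $|Z(\mathbf v)|\le D^{-1}$.

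A $\kappa$-alternating stacking supplies $\kappa$ disjoint such arcs, and then $|Z(\mathbf v)|\le D^{-\kappa}$. Summing in (3) proves Theorem 2(b). ∎

## 3. Norms of characters of unitary groups

Write $e_m$, $h_m$ and $s_\mu$ for the elementary, complete and Schur symmetric polynomials in the eigenvalues. Thus $c_m=(-1)^me_m$.

A Haar element of $U(d)$ is the product of a uniform scalar and an independent Haar element of $SU(d)$. Functions invariant under scalar multiplication therefore have the same Haar integrals and the same word expectations on the two groups.

If $\xi$ is the character of a subrepresentation of the representation with character $\xi'$, then $\|\xi\|_{2k}\le\|\xi'\|_{2k}$ for every positive integer $k$. Indeed, $\|\xi\|_{2k}^{2k}$ is the sum of the squared multiplicities in $\xi^k$.

**Lemma 6** (cf. [DG]). Let $\gamma=(\gamma_1,\dots,\gamma_N)$ be a sequence of nonnegative integers. On $U(d)$, both $\|\prod_ih_{\gamma_i}\|_2^2$ and $\|\prod_ie_{\gamma_i}\|_2^2$ are at most the number of $N\times N$ nonnegative integer matrices with row sums $\gamma$ and column sums $\gamma$.

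*Proof.* The two products equal $\sum_\lambda K_{\lambda\gamma}s_\lambda$ and $\sum_\lambda K_{\lambda\gamma}s_{\lambda'}$, where $K_{\lambda\gamma}$ are the Kostka numbers and $\lambda'$ is the conjugate partition. The Schur functions that do not vanish on $U(d)$ are orthonormal. By the RSK correspondence, $\sum_\lambda K_{\lambda\gamma}^2$ counts the stated matrices. ∎

**Proof of Theorem 1(a).** An $N\times N$ matrix with all line sums $m$ is determined by $(N-1)^2$ of its entries. Since $|e_m|=|e_{d-m}|$ on $U(d)$, Lemma 6 gives $\int|c_m|^{2N}\le(m_*+1)^{(N-1)^2}$. Apply Theorem 2(a) and use $\sum_{\ell_i>0}(\ell_i-1)^2\le(\ell-1)^2$. ∎

The same proof gives $\mathbb E_w|h_m|^2\le(m+1)^{(\ell-1)^2}$ for all $m$ and $d$.

For a nonempty partition $\mu$, let $b$ be the side of the largest square contained in its diagram. Define
$$L(\mu)=b\sum_{i=1}^b\Bigl[\log\Bigl(1+\frac{\mu_i}b\Bigr)+\log\Bigl(1+\frac{\mu_i'}b\Bigr)\Bigr],\qquad L(\varnothing)=0.$$

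Given an irreducible character $\chi$ of $U(d)$ or $SU(d)$, shift its highest weight so that its $\lceil d/2\rceil$-th coordinate is zero. This does not affect $|\chi|$. The weight becomes
$$(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1),$$
where $\mu$ and $\nu$ are partitions with at most $\lfloor d/2\rfloor$ rows. Put $L(\chi)=L(\mu)+L(\nu)$. Up to a determinant twist, $\chi$ is a constituent of $s_\mu\overline{s_\nu}$.

**Lemma 7.**

(i) $\|\chi\|_{2k}\le\exp(6kL(\chi))$ for every integer $k\ge1$.

(ii) If $\chi(1)>1$, then
$$L(\chi)\,\log\frac{d^2}{48\log\chi(1)}\le8\log\chi(1).$$

(iii) $\sum_\mu\exp(-2L(\mu))<2$, where the sum is over all partitions. Consequently, $\sum_{\chi\in\operatorname{Irr}SU(d)}\exp(-2L(\chi))<4$.

*Proof.* (i) Build $\mu$ by adding its first $b$ rows, and then the remaining parts of its first $b$ columns. By Pieri's rules, $s_\mu$ is a constituent of $HE$, where
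$$H=\prod_{i\le b}h_{\mu_i},\qquad E=\prod_{i\le b}e_{\mu_i'-b}.$$
Apply Lemma 6 to $H^{2k}$ and $E^{2k}$, with $N=2kb$, and ignore the column constraints. This gives
$$\|H\|_{4k}\le\prod_{i\le b}\binom{\mu_i+N}N^{1/2},\qquad\|E\|_{4k}\le\prod_{i\le b}\binom{\mu_i'+N}N^{1/2}.$$
For $a\ge b$ we have
$$\binom{a+N}N\le\bigl(e(1+a/N)\bigr)^N\le(1+a/b)^{3N}.$$
Thus $\|s_\mu\|_{2k}\le\|H\|_{4k}\|E\|_{4k}\le\exp(3kL(\mu))$. Now use $\|\chi\|_{2k}\le\|s_\mu\|_{4k}\|s_\nu\|_{4k}$.

(ii) Weyl's dimension formula gives $\chi(1)\ge s_\mu(1^d)$ and $\chi(1)\ge s_\nu(1^d)$. Suppose that $\mu\ne\varnothing$, and put $n=\lceil d/2\rceil\ge b$. For a positive integer $a$, set
$$R(a)=\prod_{t=1}^a\frac{n+t}{b+t}=\prod_{t=b+1}^n\Bigl(1+\frac at\Bigr).$$
Concavity gives $\log(1+a/t)\ge(b/t)\log(1+a/b)$ for $t\ge b$. Also, $\sum_{t=b+1}^n1/t\ge\log\frac{n+1}{b+1}\ge\log\frac d{4b}$. Therefore
$$\log R(a)\ge b\log(1+a/b)\,\log\frac d{4b}.\tag{9}$$

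We apply the hook-content formula to the rows and to the columns of $\mu$.

*Rows.* Let $\alpha$ consist of the first $b$ rows of $\mu$. A semistandard tableau of shape $\alpha$ with entries at most $n$ extends to shape $\mu$ by filling each row $i>b$ with $n+i\le d$. So $s_\mu(1^d)\ge s_\alpha(1^n)$.

The hook length of $(i,j)\in\alpha$ is at most $\mu_i-j+b-i+1$. Row $i$ therefore contributes at least
$$\prod_{t=1}^{\mu_i}\frac{n-i+t}{b-i+t}\ge R(\mu_i)$$
to the hook-content product for $s_\alpha(1^n)$.

*Columns.* Let $\beta$ consist of the first $b$ columns of $\mu$. Since $\mu-\beta$ is weakly decreasing, Weyl's formula gives $s_\mu(1^d)\ge s_\beta(1^d)$.

For $(i,j)\in\beta$, put $t=\mu_j'-i+1$. The content factor $d+j-i$ is at least $n+t$, and the hook length is at most $b+t$. So column $j$ contributes at least $R(\mu_j')$.

Combining the two estimates with (9), we obtain
$$L(\mu)\log\frac d{4b}\le2\log\chi(1).\tag{10}$$

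In Weyl's formula for $s_\mu(1^d)$, each of the $bn$ pairs with $i\le b$ and $j>\lfloor d/2\rfloor$ contributes at least $1+b/d\ge2^{b/d}$. All other pairs contribute at least one. Hence $\chi(1)\ge2^{b^2/2}$, and so $b^2\le3\log\chi(1)$. Substituting in (10) gives
$$L(\mu)\log\frac{d^2}{48\log\chi(1)}\le4\log\chi(1).$$
This also holds for $\mu=\varnothing$. Add the same inequality for $\nu$.

(iii) A partition is determined by its first $b$ row lengths and first $b$ column lengths. Since $(1+a/b)^b\ge1+a$,
$$\sum_\mu\exp(-2L(\mu))\le\sum_{b\ge0}\Bigl(\sum_{a\ge1}(1+a)^{-2}\Bigr)^{2b}<2.$$
The pair $(\mu,\nu)$ determines the character of $SU(d)$. ∎

**Proof of Theorem 3(a).** The case $\chi(1)=1$ is trivial. Otherwise, Lemma 7(ii) and the choice of $\eta$ give $6\ell^2L(\chi)\le\delta\log\chi(1)$. Lemma 7(i) gives
$$M_w(\chi)\le\prod_{\ell_i>0}\|\chi\|_{2\ell_i}^{\ell_i}\le\exp(6\ell^2L(\chi)).\tag{11}$$
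The bound in Theorem 2(a) is the square of the middle expression. Both assertions now follow from Theorem 2. ∎

## 4. Proof of Theorem 1(b)

We first record a consequence of Lemma 7. For fixed $N$ and all sufficiently large $d$,
$$\chi(1)\le d^N\quad\Longrightarrow\quad L(\chi)\le8N\ \text{ and }\ |\mu|+|\nu|\le K(N),\tag{12}$$
where $K(N)$ depends only on $N$. The first conclusion follows from (ii). The second holds because, by (iii), only finitely many partitions have $L(\mu)\le8N$.

**Lemma 8.** For every non-power $u$ there is $\eta_u>0$ such that, for each fixed integer $N\ge1$ and all large $d$,
$$\sum_{\substack{\chi\in\operatorname{Irr}SU(d)\\ d^N/2\le\chi(1)\le\exp(\eta_ud^2)}}|\mathbb E_u\chi|=O_{u,N}(d^{-N}).$$

*Proof.* Put $B=6|u|^2+2$ and $\eta_u=\exp(-16B)/48$, where $|u|$ is the length of $u$. By Theorem 2(b) and (11),
$$|\mathbb E_u\chi|\le\exp(-2L(\chi))\cdot\frac{\exp(BL(\chi))}{\chi(1)}.$$
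If $\chi(1)\le d^{2N}$, the last fraction is $O_{u,N}(d^{-N})$ by (12). Otherwise, Lemma 7(ii) bounds it by $\chi(1)^{-1/2}\le d^{-N}$. Sum using Lemma 7(iii). ∎

A nontrivial irreducible character of $SU(d)$ has degree at least $d$. If the centre acts trivially, the degree is at least $d^2-d\ge d^2/2$. Indeed, the highest weight then dominates the highest root, so every root is a weight.

**Proposition 9.** Let $u$ be a non-power and $n\ge1$. Let $\psi$ be a homogeneous symmetric polynomial in the $d$ eigenvalues, of degree at most $n$ in each of them. Then
$$\mathbb E_u|\psi|^2=\bigl(1+O_{u,n}(d^{-2})\bigr)\int_{U(d)}|\psi|^2 .$$

*Proof.* Normalize so that $\|\psi\|_2=1$. For fixed $d$ these polynomials lie in a finite-dimensional space, so we may assume that $d$ is large. The function $\phi=|\psi|^2$ is invariant under scalars, so we may work on $SU(d)$.

Write $\psi=\sum_\lambda a_\lambda s_\lambda$. The partitions occurring have the same size, at most $d$ rows and at most $n$ columns. There are at most $(d+1)^n$ of them, and they give distinct irreducible characters of $SU(d)$.

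Each $s_\lambda$ is a constituent of $\prod_{j\le n}e_{\lambda_j'}$, and so has degree at most $2^{nd}$. Thus
$$\mathbb E_u\phi-1=\sum_{\chi\ne1}\langle\phi,\chi\rangle\,\mathbb E_u\chi,\tag{13}$$
where every contributing $\chi$ has trivial central character and satisfies
$$d^2/2\le\chi(1)\le4^{nd}\le\exp(\eta_ud^2).$$
Put $N=3n^2+2$, and split the sum at degree $d^N$.

*Large degrees.* There are $(d+1)^{4n^2}$ matrices of size $2n\times2n$ with entries in $\{0,\dots,d\}$. Lemma 6 therefore gives $\|s_\lambda\|_4\le(d+1)^{n^2}$. Since $\sum|a_\lambda|\le(d+1)^{n/2}$,
$$|\langle\phi,\chi\rangle|\le\|\psi\|_4^2\le(d+1)^{3n^2}.$$
By Lemma 8, the terms with $\chi(1)>d^N$ contribute $O(d^{-2})$ to (13).

*Small degrees.* If $\chi(1)\le d^N$, then by (12) it is a constituent of a product of at most $K=K(N)$ factors, each equal to $\operatorname{tr}$ or $\overline{\operatorname{tr}}$.

Suppose a highest weight has at most $j$ distinct entries. By Pieri's rule, multiplying its character by one such factor produces at most $j$ irreducible constituents, each with at most $j+1$ distinct entries. Our weights $\lambda$ have at most $n+1$ distinct entries. Hence $s_\lambda\chi$ and $s_\lambda\overline\chi$ have at most $(n+K)^K$ constituents, counted with multiplicity.

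The nonnegative matrix $(\langle s_\lambda,s_\sigma\chi\rangle)_{\lambda,\sigma}$ thus has row and column sums at most $(n+K)^K$. Its operator norm obeys the same bound, so
$$|\langle\phi,\chi\rangle|=|\langle\psi,\psi\chi\rangle|\le(n+K)^K.$$
By Lemma 8 with exponent $2$, these terms also contribute $O(d^{-2})$. ∎

Applying Proposition 9 to $\psi(g)=c_m(g^p)^k$, with $n=pk$, proves the asymptotic formula in Theorem 1(b). To evaluate the second moment, we use the following result.

**Rains' theorem** [R, Theorem 1.3]. If $X$ is Haar distributed in $U(d)$, then the eigenvalues of $X^p$ are distributed as the union of the eigenvalues of independent Haar unitaries of sizes $d_j=\lceil(d-j)/p\rceil$, for $0\le j<p$.

Together with the orthonormality of the $e_i$, it gives
$$\int|c_m(g^p)|^2\,dg=\#\Bigl\{(m_0,\dots,m_{p-1})\in\mathbb Z^p:\ 0\le m_j\le d_j,\ \sum_jm_j=m\Bigr\}.$$
This count is positive, symmetric under $m\mapsto d-m$, and at most $(m_*+1)^{p-1}$.

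If $m\le d/2$ and $d\ge3p$, any choice of $m_1,\dots,m_{p-1}$ within $m/(4p^2)$ of $m/p$ extends to an admissible tuple. So the count is $\asymp_p(m_*+1)^{p-1}$. This gives the stated order of $\mathbb E_w|c_m|^2$ for large $d$. For the finitely many remaining $d$, the expectation is positive because $c_m(I)\ne0$. Theorem 1 is proved. ∎

**Sharpness of the error.** For $0<m<d$, the character $|c_m|^2$ contains the trivial character and the adjoint character of degree $d^2-1$. Frobenius' formula gives
$$\mathbb E_{[x,y]}|c_m|^2\ge1+\frac1{d^2-1}.$$

**The whole characteristic polynomial.** Apply Proposition 9 to each coefficient of $\det(1-zg)^k$ as a polynomial in $z$, and sum. Using the Haar moments computed by Keating and Snaith [KS], we obtain for every non-power $w$
$$\frac1{2\pi}\int_0^{2\pi}\mathbb E_w\bigl|\det(1-e^{it}\,\cdot\,)\bigr|^{2k}\,dt=\bigl(1+O_{\ell,k}(d^{-2})\bigr)\prod_{j=0}^{d-1}\frac{j!\,(j+2k)!}{(j+k)!^2}.$$

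## 5. Proof of Theorem 3(b)

Take $v=x^ay^a$ with an integer $a>8/\delta$. For an integer $N\ge2$ to be chosen, consider the irreducible character
$$\xi(g)=\prod_{i<j}\frac{z_i^N-z_j^N}{z_i-z_j}$$
of $U(d)$, where the $z_i$ are the eigenvalues of $g$. Its highest weight is $(N-1)(d-1,\dots,1,0)$, and its degree is $D=N^{\binom d2}$.

If $\|g-I\|\le1/(2N)$ in operator norm, each factor is a sum of $N$ monomials within $1/2$ of $1$. Hence $|\xi(g)|^2\ge2^{-d^2}D^2$.

For $0<t\le1$, the usual volume argument in $M_n(\mathbb C)$ gives a $t$-net of $U(n)$ with at most $(3/t)^{2n^2}$ points. So a ball of radius $t$ in $U(n)$ has Haar measure at least $(t/3)^{2n^2}$.

The block sizes in Rains' theorem for the $a$-th power satisfy $\sum d_j^2\le d^2/a+a$. Therefore
$$\mathbb P\Bigl(\|X^a-I\|\le\frac1{4N}\Bigr)\ge(12N)^{-2(d^2/a+a)}.$$
Applying this to both variables of $v$ gives
$$\mathbb E_v|\xi|^2\ge2^{-d^2}(12N)^{-4(d^2/a+a)}D^2.\tag{14}$$

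Now write $|\xi|^2=\sum n_\chi\chi$. Scalars act trivially in each constituent, so the choice between $U(d)$ and $SU(d)$ does not matter. The highest weights lie in $(-Nd,Nd)^d$, so there are at most $(2Nd)^d$ distinct constituents. Counting dimensions gives
$$n_\chi\chi(1)\le D^2,\qquad n_\chi=\langle\xi,\xi\chi\rangle\le\chi(1).$$
If every constituent satisfied $|\mathbb E_v\chi|\le\chi(1)^{1-\delta}$, we would have
$$\mathbb E_v|\xi|^2\le\sum_\chi\bigl(n_\chi\chi(1)\bigr)^{1-\delta/2}\le(2Nd)^dD^{2-\delta}.$$
Comparison with (14), as $d\to\infty$, would give
$$\frac\delta2\log N\le\log2+\frac4a\log(12N)+o(1).$$
Since $4/a<\delta/2$, this is false for a sufficiently large fixed $N$ and all large $d$. Every constituent has degree at most $D^2\le N^{d^2}$, so we may take $C=\log N$. ∎

## 6. Proof of Theorem 4

Let $X$ be Haar distributed in $U(d)$. By Rains' theorem and Dyson's classical sine-kernel limit for Haar unitaries, $\Xi(X^p)$ converges to the stated process. We compare it with $\Xi(W)$, where $W=w(X_1,\dots,X_r)$.

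Let $\mathcal F$ be the space of real continuous functions $f$ that satisfy $f(x)=O((1+x^2)^{-1})$ and have compactly supported Fourier transform. Fix $f\in\mathcal F$. By Poisson summation,
$$S(g):=\int f\,d\Xi(g^p)=\operatorname{tr}Q(g),\qquad Q(z)=\frac1d\sum_{j\in\mathbb Z}\widehat f(j/d)\,e^{-ij\theta}z^{pj}.$$
On the unit circle $\mathbb T$ with normalized measure, $Q$ is a real trigonometric polynomial of degree $O(d)$. Since it is obtained by periodizing $f$, it satisfies
$$\|Q\|_\infty=O(1),\qquad\|Q\|_1=O(d^{-1}),\qquad\|Q\|_2=O(d^{-1/2}).$$
All estimates below are uniform in $\theta$.

**Step 1: Haar moments.** The $j$-point correlation function of the eigenvalues of $X$ is the determinant of a positive semidefinite matrix with diagonal entries $d$. It is therefore at most $d^j$. Expanding the product $\prod_i\bigl(1+(e^{|Q(z_i)|}-1)\bigr)$ over the eigenvalues gives
$$\int_{U(d)}e^{|S|}\le\exp\Bigl(d\int_{\mathbb T}(e^{|Q|}-1)\Bigr)=O(1).\tag{15}$$

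**Step 2: from $U(d)$ to $SU(d)$.** Fix an integer $k\ge1$. Expanding in characters gives
$$\int_{SU(d)}S^k=\sum_{n\in\mathbb Z}\int_{U(d)}S^k\,\overline{\det}^{\,n}.$$
Only $O(1)$ terms are nonzero, because $S^k$ has total degree $O(d)$.

By Weyl's integration formula, the $n$-th term equals $\langle S^k\Psi_0,\Psi_n\rangle$, where $\Psi_n$ is the unit vector $z^n\wedge\dots\wedge z^{n+d-1}$ in $\bigwedge^dL^2(\mathbb T)$.

For an operator $A$ on $L^2(\mathbb T)$, let $\widetilde A$ be the sum of its actions on the $d$ factors of the exterior power. This construction preserves commutators, and $S=\widetilde Q$ as a multiplication operator. If $A$ is normal of finite rank, diagonalizing it shows that $\|\widetilde A\|$ is at most the trace norm of $A$.

For $n\ne0$, choose $a\in\{0,\dots,d-1\}\setminus\{n,\dots,n+d-1\}$, and let $P$ be the projection onto $z^a$. Then $\widetilde P\Psi_0=\Psi_0$ and $\widetilde P\Psi_n=0$. Hence
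$$\langle S^k\Psi_0,\Psi_n\rangle=\langle[S^k,\widetilde P]\Psi_0,\Psi_n\rangle=\sum_{j=0}^{k-1}\bigl\langle\widetilde{[Q,P]}\,S^j\Psi_0,\ S^{k-1-j}\Psi_n\bigr\rangle.$$
The operator $[Q,P]$ is skew-adjoint, of finite rank, and has trace norm at most $2\|Q\|_2$. Also, $\|S^j\Psi_n\|^2=\int_{U(d)}S^{2j}=O(1)$ for every $n$, by (15). It follows that
$$\int_{SU(d)}S^k=\int_{U(d)}S^k+O(d^{-1/2}).\tag{16}$$

**Step 3: word moments.** By (15) and (16), $S^k$ has bounded norm in $L^2(SU(d))$. Its character coefficients are therefore bounded.

Every character that occurs in $S^k$ is a constituent of a tensor product of $O(d)$ copies of $\mathbb C^d$ and its dual. Its degree is thus at most $d^{O(d)}\le\exp(\eta_ud^2)$ for large $d$. Lemma 8 with $N=1$, together with (16), gives
$$\mathbb E_uS^k=\int_{U(d)}S^k+O(d^{-1/2})\tag{17}$$
for the word measure on $SU(d)$. The word measure on $U(d)$ differs by an independent random scalar, which only changes $\theta$. By uniformity in $\theta$, (17) holds there too.

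**Step 4: convergence in law.** By (15), every subsequence has a further subsequence along which $S(X)$ converges, in law and in all moments, to a law determined by its moments. By (17), $\int f\,d\Xi(W)$ has the same limit along that subsequence. Therefore
$$\mathbb E\exp\Bigl(i\int f\,d\Xi(W)\Bigr)-\mathbb E\exp\Bigl(i\int f\,d\Xi(X^p)\Bigr)\longrightarrow0\qquad(f\in\mathcal F).\tag{18}$$

Choose a nonnegative Schwartz function $J$ with integral one and compactly supported Fourier transform. The convolution $J*(1+x^2)^{-1}$ belongs to $\mathcal F$ and dominates a positive multiple of $(1+x^2)^{-1}$. By (15) and (17), both point processes therefore satisfy
$$\mathbb E\int(1+x^2)^{-1}\,d\Xi=O(1).$$

Put $J_t(x)=t^{-1}J(x/t)$. Every real $f\in C_c(\mathbb R)$ is the limit, as $t\to0$, of $f*J_t\in\mathcal F$ in the norm $\sup_x(1+x^2)|f(x)|$. Hence (18) extends to all real $f\in C_c(\mathbb R)$.

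It follows that, for each such $f$, the variable $\int f\,d\Xi(W)$ converges in law to the corresponding statistic of the limiting process. This is convergence in law of point processes. ∎
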